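\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\St}{{\rm St}}
\newcommand{\ind}{{\rm ind}}
\begin{document}

\title{Invariant linear forms and local epsilon factors\\ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Prasad's theorem on trilinear forms and epsilon factors is a case of the local Gross--Prasad conjecture, which is known in characteristic zero. We prove the conjecture over every local field of positive characteristic, including characteristic two, for orthogonal groups of every rank and corank. On the way we obtain multiplicity one and the Langlands parametrization for these groups. The main step shows that all branching multiplicities, and all the associated Ext groups, are preserved on passing to a sufficiently close $p$-adic field.
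\end{abstract}

\section{Triple products and orthogonal groups}

Fix a non-Archimedean local field $F$. Consider infinite dimensional irreducible representations $\pi_1,\pi_2,\pi_3$ of $GL_2(F)$ whose central characters have product $1$. A theorem of Prasad says that $\pi_1\otimes\pi_2\otimes\pi_3$ has a nonzero invariant linear form exactly when its epsilon factor is $1$. It is proved in [P1] in odd residue characteristic, and in [P2] for all $p$-adic fields by means of number fields. Neither method reaches ${\mathbb F}_{2^r}((t))$.

The theorem is the case $SO_4\times SO_3$ of the conjecture of Gross and Prasad [GP], [GGP1]. In characteristic zero the following are known in every rank.

\begin{enumerate}
\item {\bf Uniqueness:} the invariant form is unique up to scalars [AGRS], [W2], [GGP1].
\item {\bf Dichotomy:} exactly one member of a generic Vogan packet has an invariant form [W2], [MW].
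\item {\bf Epsilon factors:} this member is determined by local root numbers [W2], [MW].
\end{enumerate}

In odd positive characteristic, uniqueness is due to Mezer [Me]. Ganapathy and Varma [GV] constructed the Langlands correspondence for split classical groups in large characteristic. We prove all three statements in every characteristic. As far as we know, they were open in characteristic two.

We first fix notation that makes sense in that case. A quadratic space $(V,Q)$ has the bilinear form $B(x,y)=Q(x+y)-Q(x)-Q(y)$. A vector is {\it singular} if $Q$ vanishes on it. Our spaces are nondegenerate: either $B$ is nondegenerate, or its radical is a line on which $Q\neq 0$. The hyperbolic plane is $\Hy$. For $\dim V$ even, put $G(V)=O(V)$ and let $\chi_V$ be the discriminant character. For $\dim V$ odd, put
$$G(V)=\{(g,d)\in O(V)\times\Z/2:\ \det g=(-1)^d\}\cong SO(V)\times \Z/2 .$$
These groups are smooth, and $G(V)=O(V)$ when $2\ne0$. Let $\Irr(V)$ be the set of irreducible representations of $SO(V)$ up to conjugation by $G(V)$. Equivalently, it is the set of irreducible representations of $G(V)$ up to twisting by characters of $G(V)/SO(V)$.

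We call $(V,W)$ a {\it pair} if $\dim V-\dim W=2r+1>0$ and the odd dimensional member is Witt equivalent to the sum of the even dimensional one and $\langle1\rangle$. The line $\langle 1\rangle$ is no restriction, since the forms can be rescaled. The pair is {\it adjacent} if $r=0$. Then either $V=W\perp\langle1\rangle$, and we let $\lambda$ be the last coordinate, or $W=e^\perp$ with $Q(e)=-1$, and we put $\lambda=B(e,\cdot)$. In both cases $G(W)$ is a subgroup of $G(V)$ fixing $\lambda$.

In general $V=V_1\perp\Hy^r$ with $(V_1,W)$ adjacent. Let $y_j,y_j^*$ be a hyperbolic basis of $\Hy^r$, and extend $\lambda$ by zero on $\Hy^r$. Let $N$ be the unipotent radical of the stabilizer of the flag defined by $y_1,\dots,y_r$. For a nontrivial additive character $\psi$, put
$$\xi(n)=\psi\Big(\sum_{j<r}B(ny_{j+1},y_j^*)+\lambda(ny_r^*)\Big),\qquad
m(\pi,\sigma)=\dim{\rm Hom}_{SO(W)N}(\pi\otimes\sigma,\xi).$$
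The multiplicity depends only on the classes $\pi\in\Irr(V)$ and $\sigma\in\Irr(W)$.

A {\it parameter} for $V$ is an isomorphism class of representations $\phi$ of $W_F\times SL_2(\C)$. It is symplectic of dimension $\dim V-1$ if $\dim V$ is odd, and orthogonal of dimension $\dim V$ and determinant $\chi_V$ otherwise. It is {\it generic} if $L(s,\phi,{\rm Ad})$ is regular at $s=1$. Let $A_\phi$ be the component group of its centralizer in $Sp$ or $SO$, and $\phi^a$ the $(-1)$-eigenspace of an involution representing $a\in A_\phi$. A parameter $\phi'$ of the opposite type defines the character
$$\chi_{\phi'}(a)=\epsilon(\tfrac12,\phi^a\otimes\phi',\psi)\,\det\phi^a(-1)^{\dim\phi'/2}\,\det\phi'(-1)^{\dim\phi^a/2}.$$
The Steinberg representation $\St$ has the parameter $\phi_{\St}=S_{2n}$ or $S_{2n-1}\oplus\chi_V$, where $S_a$ is the irreducible representation of $SL_2(\C)$ of dimension $a$.

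We identify representations of $GL_k$ with their parameters, put $\nu=|\det|$, and write $\times$, $\rtimes$ for normalized induction. Let $\rho$ be cuspidal. The two standard intertwining operators between the representations induced from $\rho\nu^s\otimes\pi$ through opposite parabolics compose to a scalar $j(s,\rho,\pi)$. Put
$$\mu(s,\rho,\phi)=\gamma(s,\rho\otimes\phi,\psi)\,\gamma(-s,\rho^\vee\otimes\phi,\psi^{-1}).$$

Here is what is known for $p$-adic fields. For the parametrization see [Ar], [AG], [CZ], [Is]; we normalize it as in [GGP1, \S17]. Part (c) is [W2], [MW].

\begin{theorem}[Arthur, Waldspurger, M\oe glin, and others]
Let $F$ have characteristic zero. There is a bijection $\pi\mapsto(\phi_\pi,\eta_\pi)$ from the union of the sets $\Irr(V')$, over the pure inner forms $V'$ of $V$, to the set of pairs $(\phi,\eta)$ with $\eta$ a character of $A_\phi$, with the following properties.
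\begin{enumerate}
\item[(a)] $\pi$ is tempered if and only if $\phi_\pi$ is bounded. The Langlands quotient of a standard module $\tau\rtimes\pi_0$ goes to $(\tau+\phi_{\pi_0}+\tau^\vee,\eta_{\pi_0})$. In odd dimension, $\eta_\pi(-1)=1$ if and only if the group is split.
\item[(b)] For tempered $\pi$ and all cuspidal $\rho$,
$$j(s,\rho,\pi)\,\mu(s,\rho,\phi_\pi)=j(s,\rho,\St)\,\mu(s,\rho,\phi_{\St}).$$
\item[(c)] If $(V,W)$ is a pair and $\phi_\pi,\phi_\sigma$ are generic, then $m(\pi,\sigma)\neq0$ if and only if $\eta_\pi=\chi_{\phi_\sigma}$ and $\eta_\sigma=\chi_{\phi_\pi}$.
\end{enumerate}
\end{theorem}

We use three further facts in characteristic zero. The first two come with the parametrization, and the third is [MW, Proposition 1.3].
\begin{enumerate}
\item[(d)] The standard gamma factor of $\pi$ defined by the doubling method [LR] is $\gamma(s,\phi_\pi,\psi)$.
\item[(e)] Write $\phi_\pi=\tau+\phi_0+\tau^\vee$, with $\phi_0$ a sum of distinct irreducibles of the same type as $\phi_\pi$. Then $\pi$ is a constituent of the representation induced from the irreducible summands of $\tau$ and a discrete series with parameter $\phi_0$.
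\item[(f)] Two standard modules have the same multiplicity as their tempered parts.
\end{enumerate}

Our main result is the following.

\begin{theorem}
Let $F$ be a local field of characteristic $p>0$, where $p=2$ is allowed.
\begin{enumerate}
\item $m(\pi,\sigma)\le1$ for every pair $(V,W)$ and all irreducible $\pi,\sigma$.
\item There is a unique system of bijections $\pi\mapsto(\phi_\pi,\eta_\pi)$, for all quadratic spaces over $F$, satisfying (a), (b) and (c).
\item Let $\phi$ be a generic symplectic parameter and $\phi'$ a generic orthogonal one. Among the representations with these parameters, over all pairs of spaces, exactly one $(\pi,\sigma)$ has $m(\pi,\sigma)\ne0$. Its odd orthogonal group is split if and only if
$$\epsilon(\tfrac12,\phi\otimes\phi',\psi)\,\det\phi'(-1)^{\dim\phi/2}=1.$$
\end{enumerate}
\end{theorem}

The proof shows that the parametrization agrees with that of Theorem 1 over sufficiently close $p$-adic fields. For triple products, no hypothesis on the field remains.

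\begin{theorem}
Let $F$ be any non-Archimedean local field, and let $\pi_1,\pi_2,\pi_3$ be as in the first paragraph, with parameters $\phi_1,\phi_2,\phi_3$. Then
$$\dim{\rm Hom}_{GL_2(F)}(\pi_1\otimes\pi_2\otimes\pi_3,\C)=\frac{1+\epsilon(\frac12,\phi_1\otimes\phi_2\otimes\phi_3)}2.$$
\end{theorem}

Parts 2 and 3 of Theorem 2 depend, through Theorem 1, on the endoscopic classification in characteristic zero. Part 1 and Theorem 3 do not.

The method is that of close fields, due to Deligne [De] and Kazhdan [K1]. Aizenbud, Avni and Gourevitch [AAG] used it to prove multiplicity one for general linear groups, and [GV] used it for the Langlands correspondence. Putting the close fields into one topological family is an idea we take from Li-Huerta [Li]. The difficulty is that the approximating fields have unbounded ramification, so any estimate that loses a power of $|2|$ is useless. We need two estimates without such a loss. Lemma 3 bounds the level of a test vector, and Lemma 5 bounds the level of a discrete series by the conductor of its parameter.

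\section{Families of local fields}

From now on $F={\mathbb F}_q((\varpi))$. Choose $p$-adic fields $F_1,F_2,\dots$ with residue field ${\mathbb F}_q$ and ramification indices $e_i\to\infty$, and denote a uniformizer of each by $\varpi$. Put $F_\infty=F$, and let $S={\mathbb N}\cup\{\infty\}$ be the one point compactification. Teichm\"uller expansions identify ${\bf F}=\bigsqcup_{i\in S}F_i$ with $S\times F$. They induce ring isomorphisms $O_i/\varpi^{e_i}\cong O/\varpi^{e_i}$, so the fibrewise field operations are continuous. Extend $\psi$, taken of conductor $O$, to a continuous family of characters of conductor $O_i$.

We freely delete finitely many points of ${\mathbb N}$. The ring $R$ of germs at $\infty$ of continuous sections of ${\bf F}$ is local and Henselian, with residue field $F$. An $R$-scheme $X$ of finite presentation gives a locally profinite space ${\bf X}=\bigsqcup X(F_i)$. By Hensel's lemma, smooth morphisms give open maps with local sections.

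We lift quadratic spaces from $F$ to $R$. Hyperbolic planes lift, and anisotropic spaces stay anisotropic by compactness. So the Witt index is preserved, and the pure inner forms over $F$ and over $F_i$ correspond. Two lifts are isometric in even dimension and similar in odd dimension, because the schemes of such maps are smooth. Thus $G(V)$ has a well defined lift. We lift a pair by lifting its even dimensional member.

Let $G$ be a product of general linear groups and at most one $G(V)$. Let $K_0$ be the stabilizer of the standard lattices and of a maximal $Q$-integral lattice. A basis of the latter at $\infty$ lifts to a basis of a maximal lattice nearby. Let $K_m$ be the principal congruence subgroup of $K_0$ in the identity component, and $e_m$ its idempotent. We take $m$ large. Over each $F_i$, the group $K_m$ has an Iwahori factorization, and $G=PK_0=K_0A^+K_0$, where $P$ is any parabolic and $A^+$ is the monoid of dominant diagonal powers of $\varpi$ [BT]. The finite group $K_0/K_m$ is independent of $i$ near $\infty$. Hence:

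\begin{quote}
the Hecke algebras ${\cal H}_m(F_i)$ of level $K_m$ are generated, for all $i$ near $\infty$, by one finite list of sections, namely $K_0/K_m$ and the elements $e_mae_m$ for generators $a$ of $A^+$.
\end{quote}

By Bernstein [Be], ${\cal H}_m(F_i)$ is finite over its finitely generated centre. Moreover, the representations generated by their $K_m$-fixed vectors form a direct factor of the category of smooth representations, which is equivalent to the category of ${\cal H}_m(F_i)$-modules and is respected by parabolic induction.

For a smooth affine group $H$ over $R$, a {\it family} of representations is a nondegenerate module $\Pi$ over $C_c^\infty({\bf H})$, with fibrewise convolution. It is in particular a sheaf on $S$, whose stalk $\Pi_i$ is a smooth representation of $H(F_i)$. A section that vanishes at $\infty$ vanishes nearby. Restriction, compact induction, tensor products and coinvariants are defined by the usual formulas and commute with stalks. The families compactly induced from compact open subgroups are projective generators with projective stalks. So the derived functors $H_j(H,\Pi)$ of coinvariants are sheaves with stalks $H_j(H(F_i),\Pi_i)$. Shapiro's lemma and the K\"unneth formula hold, since the natural maps are isomorphisms on stalks.

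Call a sheaf {\it constant} if it is free of finite rank near $\infty$. Kernels, cokernels and extensions of constant sheaves are constant. Call a sheaf {\it separated} if finitely many sections that are linearly independent at $\infty$ are so nearby. A finitely generated separated sheaf is constant. A family of representations of $G$ is {\it admissible} if it is finitely generated and every $\Pi^{K_m}$ is constant. The generators of ${\cal H}_m$ then act on $\Pi_i^{K_m}$ by the same matrices for all $i$ near $\infty$.

\begin{lemma}
\begin{enumerate}
\item A finitely generated separated family whose stalk at $\infty$ has finite length is admissible.
\item Admissible families are stable under kernels, cokernels, parabolic induction and Jacquet functors. Subrepresentations and morphisms of their stalks at $\infty$ extend to the families.
\item Every irreducible representation $\pi$ of $G(F)$ is the stalk of an admissible family $(\pi_i)$, which is unique near $\infty$. For large $i$, $\pi_i$ is irreducible, and it is cuspidal, discrete or tempered if and only if $\pi$ is. If $\pi\not\cong\pi'$, then $\pi_i\not\cong\pi'_i$ for large $i$.
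\item Let $G=G(V)$ with $V\neq\Hy$, and fix $m$. For large $i$, every discrete series of $G(F_i)$ with a $K_m$-fixed vector is $\pi_i$ for one of the finitely many such representations $\pi$ of $G(F)$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof :} 1. Take $m$ such that $K_m$ fixes the generators, and lift a basis of $\Pi_\infty^{K_m}$. Near $\infty$, the span of the lifts is free, contains the generators of $\Pi$, and is stable under the generators of ${\cal H}_m$. It is therefore $\Pi^{K_m}$.

2. Kernels and cokernels have constant invariants, and they are finitely generated by Bernstein's theorem. The $K_m$-invariants of an induced family are a finite sum, indexed by $(P\cap K_0)\backslash K_0/K_m$, of invariants of the inducing family. By Jacquet's lemma, the invariants of a Jacquet module are the quotient of $\Pi^{K_m}$ by the generalized kernel of a suitable $e_mae_m$. Both are constant. Finite generation follows from Bernstein's theorem and from $G=PK_0$ respectively.

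A subrepresentation of $\Pi_\infty$ gives a constant ${\cal H}_m$-submodule of $\Pi^{K_m}$ for every large $m$. By Bernstein's equivalence, any two of these generate the same subfamily near $\infty$, which is thus admissible. Morphisms extend because their graphs do.

3. By part 2, it suffices for existence to treat cuspidal $\pi$. Extend a matrix coefficient to a locally constant function on ${\bf G}$ with compact support, working modulo the central element $\varpi$ in each general linear factor. The family of functions that it generates is separated and has stalk $\pi$, so part 1 applies. Uniqueness follows from part 2. The remaining properties can be read from the matrices of the generators on $\pi^{K_m}$. For cuspidality, discreteness and temperedness one uses Casselman's criteria, since the nonzero eigenvalues of the $e_mae_m$ give the exponents.

4. This is Kazhdan's argument. The algebra ${\cal H}_m(F)$ is finitely presented, and its relations hold near $\infty$. We get surjections ${\cal H}_m(F)\to{\cal H}_m(F_i)$ which match the generators. A simple module pulls back to a simple module, and a discrete one to a discrete one, by the criterion just used. The finiteness is Harish-Chandra's theorem [W1, VIII.1.2]. \hfill$\Box$

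\medskip

By Deligne [De], the Weil groups of $F$ and $F_i$ have the same quotient by the upper ramification group of index $l\le e_i$, compatibly with class field theory. So a parameter $\phi$ over $F$ defines a parameter $\phi_i$ for large $i$, with the same conductor and the same $L$- and $\epsilon$-factors. For $GL_k$, our $\pi_i$ is Kazhdan's transfer of $\pi$. Hence, if $\pi$ has parameter $\phi$, then $\pi_i$ has parameter $\phi_i$ for large $i$ [Ga], [ABPS].

For a pair $(V,W)$ over $R$ and families $\Pi,\Sigma$ on $G(V),G(W)$, put
$$H_j(\Pi,\Sigma)=H_j\big(G(W)N,\ \Pi\otimes\Sigma\otimes\xi^{-1}\big).$$
The dual of its stalk at $i$ is ${\rm Ext}^j_{G(W)N}(\Pi_i\otimes\Sigma_i,\xi)$.

\begin{theorem}
If $\Pi$ and $\Sigma$ are admissible, then $H_j(\Pi,\Sigma)$ is constant for every $j$.
\end{theorem}

We prove this in the next section. It already gives the case of triple products.

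\medskip

\noindent{\bf Proof of Theorem 3 :} In characteristic zero this is [P1] and [P2, Theorem 2], together with the comparison of epsilon factors in [Ra].

In positive characteristic, one of the three central characters is trivial on $-1$, hence is a square. After twisting and renumbering, $\pi_3$ has trivial central character. Take $V=(M_2,-\det)$, $e=1$ and $W=e^\perp$. Then
$$SO(V)=\{(g_1,g_2):\det g_1=\det g_2\}/{\mathbb G}_m,$$
and $SO(W)$ is the diagonal $PGL_2$.

Extend the three representations to families. The relations among the central characters persist. The restriction of the family $\pi_1\otimes\pi_2$ to $SO(V)$ is separated. It is finitely generated, because the subgroup $\det g_1=\det g_2$ is cocompact modulo the centre. Its stalk at $\infty$ has finite length [LL]. So its induction $\Pi$ to $G(V)$ is admissible by Lemma 1.

The stalks of $H_0(\Pi,\pi_3)$ are dual to the spaces of invariant trilinear forms. By Theorem 4, these have the same dimension over $F$ and over $F_i$ for large $i$. The epsilon factors also agree. \hfill$\Box$

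\section{Branching in families}

The following model treats the two kinds of adjacent pairs together. Let $E$ be an even dimensional quadratic space. A {\it path} is a sequence $z_0,z_1,\dots$ in $E$ with
$$Q(z_0)=-1,\qquad Q(z_k)=0\ \ (k>0),\qquad B(z_k,z_{k+1})=1,$$
in which non-consecutive vectors are orthogonal. Put $Z^k=\langle z_0,\dots,z_{k-1}\rangle$ and $V^k=(Z^k)^\perp$, and let $G^k\subset O(E)$ be the pointwise stabilizer of $Z^k$.

Since $Z^{k+2}\cong Z^k\perp\Hy$, all these spaces are nondegenerate. Restriction and the Dickson invariant identify $G^k$ with $G(V^k)$. The pair $(V^k,V^{k+1})$ is adjacent, with $\lambda=\pm B(z_k,\cdot)$, and every adjacent pair arises in this way with $k=0$ or $1$. Given $z_0,\dots,z_k$, the next vector $z_{k+1}$ exists if and only if $V^k$ is isotropic. The nondegeneracy of $Z^k$ and $Z^{k+1}$ gives
\begin{equation}\label{nosing}
Z^{k+1}\cap V^k\ \mbox{ contains no nonzero singular vector.}
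\end{equation}

The next lemma is the filtration of [GGP1, \S15] and [MW, \S1], here in families and without dividing by $2$.

\begin{lemma}
Let $(V,W)$ be adjacent, $V=V_0\perp\Hy^k$, and $\pi_0$ an admissible family on $G(V_0)$. Let $\tau$ be a family on $GL_k$ which is either irreducible cuspidal or a product of unramified characters. Then $(\tau\rtimes\pi_0)|_{G(W)}$ contains the subfamily
$$\ind_{G(V_0)N}^{G(W)}(\pi_0\otimes\xi^{-1}),$$
where $N$ and $\xi$ belong to the pair $(W,V_0)$. The quotient is filtered by families of the form $\nu^{1/2}\tau^{(j)}\rtimes Y_j$ with $0\le j<k$, where $\tau^{(j)}$ is the Bernstein--Zelevinsky derivative. If $W=W_0\perp\Hy^k$ then $Y_0=\pi_0|_{G(W_0)}$; otherwise the term $j=0$ is absent.
\end{lemma}

\noindent{\bf Proof :} Write $(V,W)=(V^l,V^{l+1})$, and let $Y\subset V$ be totally singular of dimension $k$. By (\ref{nosing}), $Y\cap Z^{l+1}=0$. Apply Witt's theorem in $E$ to $Y\oplus Z^{l+1}$. It shows that $G(W)$ is transitive on the closed set $\{\lambda|_Y=0\}$ and on its open complement. Witt's theorem also holds over local rings [Kn, \S4], so the orbit maps have Zariski local sections. Mackey's exact sequence is therefore an exact sequence of families. The closed orbit gives the term $j=0$.

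On the open orbit, write $Y=Y'\oplus\langle x\rangle$ with $Y'=Y\cap W$ and $\lambda(x)=1$. The stabilizer of $Y$ consists of the elements that preserve $Y'$ and fix $x$ modulo $Y'$. It is $(GL(Y')\times G(V_0))\ltimes U$, where $U$ is the unipotent radical of the stabilizer of $Y'$ in $G(W)$. It acts on $Y$ through the mirabolic subgroup, and on $\pi_0$ through $G(V_0)$. The map from $U$ to the unipotent radical of the mirabolic is given by $B(x,\cdot)$, which up to sign is the linear form $\lambda$ of the pair $(W,V_0)$.

Now insert the filtration of [BZ] on the restriction of $\tau$ to the mirabolic. It is defined in families, because the Fourier transform preserves $C_c^\infty({\bf F})$. Its pieces give the terms $0<j<k$, and its bottom piece gives the stated subfamily tensored with the sheaf $\tau^{(k)}$. This sheaf has one dimensional stalks, so it is constant once it has a section that is nonzero near $\infty$. For cuspidal $\tau$, take a vector with a matrix coefficient whose Whittaker integral is nonzero at $\infty$. For a product of characters, take a function supported in the open Bruhat cell. \hfill$\Box$

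\medskip

\noindent{\bf Proof of Theorem 4 :} The induction is modelled on Prasad's proof that the Ext groups are finite dimensional [P3]. Say that $(\Pi,\Sigma)$ is {\it good} if all the $H_j(\Pi,\Sigma)$ are constant. If two terms of a short exact sequence, in either variable, are good, then so is the third. By Lemma 1 we may thus assume that both families are irreducible.

In Lemma 2, take a product $\tau_k$ of $k$ unramified characters in general position. The eigenvalues of the central element $\varpi$ on the Jacquet modules of $\Sigma_i$ do not depend on $i$. So the pieces $\nu^{1/2}\tau_k^{(j)}\rtimes Y_j$ have no homology against $\Sigma$, and
\begin{equation}\label{pad}
H_*(\tau_k\rtimes\pi_0,\Sigma)\cong H_*(\Sigma,\pi_0).
\end{equation}
It is therefore enough to treat adjacent pairs. Let $c$ be the total number of factors $GL_k$ with $k\ge2$ in the cuspidal supports of $\Pi$ and $\Sigma$. We use induction on $(c,\dim V)$, in lexicographic order.

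Suppose first that $\Pi$ is cuspidal. Its stalks are direct summands of $C_c^\infty(G(V))$, so $H_j=0$ for $j>0$. For the same reason, the linear forms
$$v\otimes u\longmapsto\int_{G(W)}\langle hv,v'\rangle\langle hu,u'\rangle\,dh$$
separate the points of the stalk of $H_0$ at $\infty$. These integrals over compact sets are locally constant in $i$, so $H_0$ is separated.

The stalks of $H_0$ are spanned by the classes of $gv\otimes u$, where $g\in G(V)$ and $v,u$ have a fixed level $m$. Take $m'$ and $h$ from Lemma 3 below. The class of $gv\otimes u$ equals that of $e_{m'}h^{-1}gv\otimes h^{-1}u$, and we may average the second factor over $K_{m'}\cap G(W)$. So $H_0$ is a quotient of the constant sheaf $\Pi^{K_{m'}}\otimes\Sigma^{K_{m'}\cap G(W)}$. Being finitely generated and separated, it is constant.

Suppose now that $\Pi$ is not cuspidal. Let $\rho\rtimes\pi_0$ have the same cuspidal support as $\Pi$, with $\rho$ irreducible cuspidal on $GL_k$ and $\pi_0$ irreducible. We claim that $(\rho\rtimes\pi_0,\Sigma)$ is good. In Lemma 2 only the subfamily and the term $j=0$ occur.

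The subfamily has homology $H_*(\Sigma,\pi_0)$. If $k=1$, this is constant by induction on the dimension. If $k\geq2$, it is constant by (\ref{pad}) and induction on $c$.

The term $j=0$ has homology
$$H_*\big(GL_k\times G(W_0),\ \nu^{1/2}\rho\otimes\pi_0\otimes r_k\Sigma\big),$$
where $r_k$ is the Jacquet functor. An irreducible constituent $\rho'\otimes\sigma'$ of $r_k\Sigma$ contributes $H_*(GL_k,\nu^{1/2}\rho\otimes\rho')\otimes H_*(\pi_0,\sigma')$. The second factor is constant by induction. The first is zero unless $\rho'$ is dual to $\nu^{1/2}\rho$. In that case the pairing and the valuation of the determinant identify it with $H_*(\Z,\C)$, as one checks on stalks. This proves the claim.

Let $\Pi'$ be any admissible family whose constituents have the cuspidal support of $\Pi$. By Frobenius reciprocity, it embeds in the sum over $k$ of the families induced from the $GL_k$-cuspidal parts of $r_k\Pi'$. This sum is good, by the claim, and has the same cuspidal support. Repeating the construction gives an exact sequence
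$$0\to\Pi\to I^0\to\cdots\to I^d\to\Pi''\to0$$
with all the $I^l$ good. Homology vanishes above the split rank of $G(W)$. So for $d$ larger than this rank, $H_j(\Pi,\Sigma)$ is the hyperhomology of $I^0\to\cdots\to I^d$ for all $j\geq0$. This is constant. \hfill$\Box$

\medskip

The remaining lemma is a uniform version of the wavefront lemma of [SV]. Over a single field of characteristic zero it follows from the Cartan decompositions of [KMS], [SV]. In characteristic two, $G^{k+2}$ lies in the parabolic subgroup of $G^k$ defined by $z_{k+1}$, but need not lie in any of its Levi subgroups. We therefore argue with norms instead of a maximal split torus.

\begin{lemma}
Let $(V,W)$ be adjacent, with congruence subgroups $K_m$ and $K_m^W$. For every $m$ there is an $m'$ with the following property. For all $i\in S$ and $g\in G(V)(F_i)$, there is $h\in G(W)(F_i)$ such that
$$hK_{m'}h^{-1}g\subset K_m^W\,g\,K_m .$$
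\end{lemma}

\noindent{\bf Proof :} Realize the pair by a path over $R$, and prolong the path until some $V^k$ is anisotropic. Suppose the lemma fails. For each $n$, choose $i_n$ and $g_n$ for which no $h$ works with $m'=n$. Let $\K$ be a nonprincipal ultraproduct of the fields $F_{i_n}$. The bounded sequences form a valuation ring $\oo\subset\K$, whose maximal ideal $\mm$ consists of the sequences tending to $0$. The residue field is one of the $F_i$, $i\in S$, so it is infinite.

In this proof, $|\cdot|$ is the valuation defined by $\oo$, and $\|\cdot\|$ denotes the norm and the operator norm defined by the lattice $E(\oo)$. An isometry satisfies $\|g^{-1}\|=\|g\|\geq1$. Let $C_k$ be the kernel of reduction modulo $\mm$ on $G^k(\oo)$. We prove the following by descending induction on $k$.

\begin{quote}
$(*)$ Every $g\in G^k(\K)$ is $b^{-1}a$, with $b\in G^{k+1}(\K)$ and $a\in G^k(\K)$, in such a way that
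$$\|a\|\le\|g^{-1}z_k\|,\qquad \|g^{-1}z_k\|\,\|b\|\le\|g\|,\qquad C_k\subset bC_{k+1}b^{-1}\cdot aC_ka^{-1}.$$
\end{quote}

The inclusion gives $b^{-1}C_kb\,g\subset C_{k+1}gC_k$. Since $C_k$ consists of the sequences tending to $1$, this contradicts the choice of $g=(g_n)$.

We begin with an observation. Let $v\in E(\K)$ have $\|v\|>1$, with $Q(v)$ and $B(v,z_j)$, $j<k$, integral. After rescaling, $v$ reduces to a nonzero singular vector of $V^k$. By (\ref{nosing}), this reduction is not orthogonal to $V^{k+1}$. Applying this to the vectors $g^{-1}v_0$ with $v_0$ integral, we get
\begin{equation}\label{norm}
\|g|_{V^{k+1}}\|=\|g\|\qquad\mbox{for } g\in G^k(\K) \mbox{ with } \|g\|>1 .
\end{equation}
We also get that $B(g^{-1}z_k,\cdot)$ has norm $\|g^{-1}z_k\|\ge 1$ on $V^k$. If $g^{-1}z_k$ is integral, this last assertion holds because $z_0,\dots,z_{k-1},g^{-1}z_k$ reduce to a path, hence to independent vectors. Finally, if $V^k$ is anisotropic, then every $g$ is integral, and $(*)$ holds with $b=1$.

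Now let $V^k$ be isotropic. Put $x=z_{k+1}$, and write $V^k=\langle x,y\rangle\perp V'$ over $\oo$, with $x,y$ a hyperbolic basis. Let $t(\alpha)$ act by $\alpha$ on $x$, by $\alpha^{-1}$ on $y$, and trivially on $\langle x,y\rangle^\perp$. For $u\in V'$, let
$$n(u)v=v+B(v,x)u-B(v,u)x-Q(u)B(v,x)x .$$
Both $t(\alpha)$ and $n(u)$ lie in $G^k$. If $\alpha=B(g^{-1}z_k,x)\ne0$, then
\begin{equation}\label{cell}
g^{-1}z_k=n(u)\,t(\alpha)^{-1}z_k,
\end{equation}
where $\alpha u$ is the $V'$-component of $g^{-1}z_k-z_k\in V^k$. Indeed, the two sides agree modulo $x$ and have the same value of $Q$.

Multiplying $g$ on the right by $G^k(\oo)$ does not affect $(*)$. In this way we can replace $x$ by any $x+u-Q(u)y$ with $u\in V'(\oo)$. If $V'\neq0$, the reductions of these vectors do not lie in a union of two proper subspaces of $V^k$. So we may assume
\begin{equation}\label{pivot}
|\alpha|=\|g^{-1}z_k\|,\qquad \|gx\|=\|g\| .
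\end{equation}
If $V'=0$, we get the first equality by exchanging $x$ and $y$ if necessary. The second then follows from (\ref{cell}), since $G^{k+1}(\K)$ is integral. In all cases the vector $u$ in (\ref{cell}) is now integral. Replacing $g$ by $gn(u)$, we have $g=h\,t(\alpha)$ with $h\in G^{k+1}(\K)$.

By induction, $h^{-1}=a'^{-1}b$ with $a'\in G^{k+2}(\K)$, $b\in G^{k+1}(\K)$ and
$$\|b\|\le\|hx\|,\qquad \|hx\|\,\|a'\|\le\|h\|,\qquad C_{k+1}\subset bC_{k+1}b^{-1}\cdot a'C_{k+2}a'^{-1},$$
where we have taken inverses in the inclusion. The element $t(\alpha)^{-1}$ has norm at most $1$ on $x^\perp\supset V^{k+2}$. So (\ref{norm}), applied to $h$, and (\ref{pivot}) give
$$\|h\|\le\|g\|=|\alpha|\,\|hx\|.$$
Hence $\|a'\|\le|\alpha|$ and $|\alpha|\,\|b\|\le\|g\|$. Put $a=a't(\alpha)$, so that $g=b^{-1}a$. Since $a'$ fixes $x$, we have $ax=\alpha x$ and $\|a\|\le|\alpha|$. This proves the two inequalities in $(*)$.

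By (\ref{cell}), every element of $C_k$ lies in $C_{k+1}\,t(s)\,n(u)$ for some $s\in1+\mm$ and $u\in\mm V'(\oo)$. It remains to see that conjugation by $a^{-1}$ sends $a'C_{k+2}a'^{-1}$, $t(s)$ and $n(u)$ into $C_k$. For the first, $t(\alpha)^{-1}C_{k+2}t(\alpha)\subset C_k$, because $C_{k+2}$ fixes $x$ and $|\alpha|\ge1$. The operators $t(s)-1$ and $n(u)-1$ are sums of operators $B(\cdot,x)w$ and $B(\cdot,w)x$ with $w\in\mm E(\oo)$. These remain congruent to $0$ after conjugation, because $\|a^{-1}x\|\,\|a^{-1}\|\le1$. \hfill$\Box$

\section{Langlands parameters}

The notation $\pi\mapsto\pi_i$ of Lemma 1 applies to $\Irr(V)$. We first show that the parameters of the $\pi_i$ stabilize. The use of Plancherel measures to determine a parameter is taken from [GI, Appendix A].

\begin{lemma}
Let $\pi\in\Irr(V)$ be tempered. There is a unique bounded parameter $\phi$ over $F$ satisfying (b), and $\pi_i$ has parameter $\phi_i$ for large $i$.
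\end{lemma}

\noindent{\bf Proof :} Fix a cuspidal $\rho$ and put $X=q^{-s}$. We claim that, for suitable measures, $j(s,\rho_i,\pi_i)=j(s,\rho,\pi)$ for large $i$. On the $K_m$-invariants of the two induced representations, the Hecke generators act by matrices over $\C[X^{\pm1}]$ that are independent of $i$ near $\infty$. Over $\C(X)$, the space of intertwining matrices is a line, by the geometric lemma. The standard operator is determined on this line by the value at $1$ of its image of a function supported on $PK_m$, and this value is a volume times a fixed vector. The claim follows, and it applies to $\St$ as well.

The discriminant characters correspond under Deligne's isomorphism, because the norm groups of a quadratic \'etale $R$-algebra form an open and closed subset of ${\bf F}^\times$. So the parameters $\phi_{\St}$ correspond. By Theorem 1(b), the function $\mu(s,\rho_i,\phi_{\pi_i})$ is then independent of $i$ for large $i$.

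With $a(\cdot)$ denoting the Artin conductor, we have
$$\mu(s,\rho,\phi)=q^{a(\rho\otimes\phi)}\,\frac{L(1-s,\rho^\vee\otimes\phi)\,L(1+s,\rho\otimes\phi)}{L(s,\rho\otimes\phi)\,L(-s,\rho^\vee\otimes\phi)}.$$
Take $\rho=1$ and let $X\to0$. The limit lies between $q^{a(\phi)}$ and $q^{a(\phi)+\dim\phi}$, so $a(\phi_{\pi_i})$ is bounded. Hence $\phi_{\pi_i}$ comes from a parameter over $F$ for large $i$, and only finitely many $\rho$, up to unramified twist, can occur in these parameters.

For unitary $\rho$, a summand $\rho^\vee\nu^{-s_0}\otimes S_a$ of a bounded parameter contributes zeros of $\mu$ at $s_0\pm\frac{a-1}2$ and poles at $s_0\pm\frac{a+1}2$. Starting from the largest $a$, one recovers all the multiplicities from the divisor of $\mu$. Applied to our finitely many $\rho$, this shows that the parameters over $F$ are eventually equal to a single $\phi$. Then (b) passes from $F_i$ to $F$, and the same argument gives uniqueness. \hfill$\Box$

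\medskip

\noindent{\bf Proof of Theorem 2 :}

\begin{enumerate}
\item {\it Multiplicities.} Choose irreducible representations $\tilde\pi,\tilde\sigma$ of $G(V),G(W)$ above $\pi,\sigma$. By Shapiro's lemma, the dimension of
$$H_0\big(\tilde\pi,\ \tilde\sigma\otimes\C[G(W)/SO(W)]\big)$$
is $m(\pi,\sigma)$ times the length of $\tilde\pi\otimes\tilde\sigma$ on $SO(V)\times SO(W)$. This length is $1$ or $2$. It is determined by whether the representation of the even orthogonal group is isomorphic to its twist, so it is preserved. By Theorem 4,
\begin{equation}\label{mult}
m(\pi,\sigma)=m(\pi_i,\sigma_i)\qquad\mbox{for large } i .
\end{equation}
This proves part 1.

\item {\it Every tempered $\pi$ has a tempered partner.} Assume that $SO(V)$ is not trivial. After scaling in the odd case, $V$ is the larger member of an adjacent pair $(V,W)$, unless it is an anisotropic plane not representing $-1$. In that exceptional case $SO(V\perp\langle1\rangle)$ is compact, and Frobenius reciprocity gives a partner.

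Otherwise, for large $m$, the $K_m^W$-fixed vectors generate a nonzero direct summand of $\tilde\pi|_{G(W)}$. By Lemma 3, this summand is generated by the projection of the finite dimensional space $\tilde\pi^{K_{m'}}$. So it has an irreducible quotient, and $m(\pi,\sigma)\ne0$ for some irreducible $\sigma$. By (\ref{mult}) and (f), we may replace $\sigma$ by the tempered part of its Langlands data.

\item {\it The parametrization.} For tempered $\pi$, define $\phi_\pi$ by Lemma 4, and take a tempered partner $\sigma$. By (\ref{mult}) and Theorem 1(c), $\eta_{\pi_i}=\chi_{\phi_{\sigma_i}}$ for large $i$. By Lemma 4 and Deligne's theorem, this is the character $\chi_{\phi_\sigma}$ of $A_{\phi_\pi}$. Thus $\eta_{\pi_i}$ is eventually constant, and we call its value $\eta_\pi$.

Extend the definition to all $\pi$ by the Langlands classification, which commutes with $\pi\mapsto\pi_i$ by Lemma 1. For every $\pi$ and large $i$, the representation $\pi_i$ now has the label $((\phi_\pi)_i,\eta_\pi)$. So (a) and (c) follow from Theorem 1, (\ref{mult}) and Deligne's theorem. Property (b) is Lemma 4.

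\item {\it Injectivity.} If $\pi$ and $\pi'$ have the same label, then $\pi_i=\pi_i'$ for large $i$. So $\pi=\pi'$ by Lemma 1.

\item {\it Surjectivity.} Given $(\phi,\eta)$, let $\pi(i)$ be the representation over $F_i$ with label $(\phi_i,\eta)$. Write $\phi=\tau+\phi_0+\tau^\vee$ as in (e). Then $\pi(i)$ is a constituent of $\tau_i\rtimes\pi_0(i)$, where $\tau_i$ is taken as a product and $\pi_0(i)$ is a discrete series with parameter $(\phi_0)_i$. Along a subsequence, the pure inner forms are fixed.

By Lemma 5 below, the $\pi_0(i)$ have bounded level. By part 4 of Lemma 1, infinitely many of them are stalks of a single family $\pi_0$. The admissible family $\tau\rtimes\pi_0$ has finite length. So one of its constituents $\pi$ satisfies $\pi_i=\pi(i)$ for infinitely many $i$, and its label is $(\phi,\eta)$.

\item {\it Uniqueness.} For tempered $\pi$, property (b) determines $\phi_\pi$. Property (c), applied to a tempered partner, then determines $\eta_\pi$. Property (a) determines the rest. This completes part 2.

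\item {\it Dichotomy.} There is exactly one $(\pi,\sigma)$ with labels $(\phi,\chi_{\phi'})$ and $(\phi',\chi_\phi)$. Its two groups come from a pair over $F_i$ by [MW], hence also over $F$. Part 3 now follows from (c), and from (a) on evaluating $\chi_{\phi'}$ at $-1$. \hfill$\Box$
\end{enumerate}

\begin{lemma}
Let $V\ne\Hy$ be a quadratic space over $R$, and let $a\geq0$. There is an $m$ such that, for all large finite $i$, every discrete series $\pi$ of $SO(V)(F_i)$ with $a(\phi_\pi)\le a$ has a nonzero $K_m$-fixed vector.
\end{lemma}

\noindent{\bf Proof :} Put $G=SO(V)$ and $n=\dim V\ge2$. Let $P_g(T)$ be the characteristic polynomial of $g\in G$, divided by $T-1$ if $n$ is odd. Put $D(g)=P_g(-1)$. This is a regular function on $G$ over $R$, and it is nonzero on every fibre, as one sees on a maximal torus. Let $1_k$ be the characteristic function of the set where $D$ has valuation $k$.

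Work over $F_i$ with $i$ finite, and give $K_0\cap G$ volume $1$. For a pseudo-coefficient $f_\pi$ of $\pi$, put
$$J(s,\pi)=\int_G f_\pi(g)|D(g)|^s\,dg=\sum_kJ_k(\pi)\,q^{-ks}.$$
Let $f_{EP}$ be the Euler--Poincar\'e function of [Ko], which up to sign is a pseudo-coefficient of $\St$. The regular orbital integrals of $f_\pi$ and $f_{EP}$ vanish off the elliptic set. On it they equal $\overline{\Theta_\pi}$ and $1$ respectively [K2], [Ko]. The Weyl integration formula gives
\begin{equation}\label{trace}
\overline{J_k(\pi)}={\rm tr}\,\pi(1_k\,f_{EP}).
\end{equation}

The function $f_{EP}$ is a signed sum of normalized orientation characters of stabilizers of facets of a chamber. Identify the building with a space of norms on $V$, as in [BT]. For a chamber through the norm attached to our maximal lattice, all the norms involved differ from the lattice norm by a factor bounded independently of $i$. So, uniformly in $i$, the function $f_{EP}$ is bounded, is supported in a fixed compact open subset $\Omega$ of ${\bf G}$, and is invariant under a fixed congruence subgroup. Consequently $1_kf_{EP}$ is invariant under a congruence subgroup depending only on $k$. It is zero for $k<0$, since $D$ is integral on compact subgroups. By (\ref{trace}), it suffices to show that $J(s,\pi)$ is nonzero and has bounded order of vanishing at $q^{-s}=0$.

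This is true for $\St$. Indeed, $\int f_{EP}=1$. The part of $\Omega$ on which $D$ has valuation greater than $k_0$ has arbitrarily small volume over $F$ when $k_0$ is large, and has the same volume over $F_i$ for large $i$. So $J_k(\St)\ne0$ for some $k\le k_0$.

We compare $\pi$ with $\St$ by the doubling method [LR]. Let $I(s)$ be the degenerate principal series of $O(V\perp-V)$, with intertwining operator $M(s)$. View its sections as functions on $O(V)$, the open set of Lagrangians that are graphs. The functional equation reads
$$\tilde\pi(M(s)\Phi)=\pm\,c(s)\,\gamma(s+\tfrac12,\tilde\pi,\psi)\,\tilde\pi(\Phi),$$
where $c(s)\ne0$ is independent of the irreducible representation $\tilde\pi$. The kernel of $M(s)$ is a power of the determinant of the pairing between two Lagrangians. On graphs this gives
$$M(s)\Phi(g)=c'(s)\int_{O(V)}\Phi(x)\,|\det(g-x)|^{s-(n-1)/2}\,dx,$$
with $c'(s)$ a monomial in $q^{-s}$.

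Take $\Phi$ supported on $-G$, with $\Phi(-g)=f_\pi(g)$, and put $\Psi=M(s)\Phi$. An isometry of determinant $-1$ has the eigenvalue $-1$, so $\Psi$ is supported on $G$. Also $|\det(1+g)|$ is $|D(g)|$ or $|2D(g)|$. Hence $\Psi(1)$ is $J(s-\frac{n-1}2,\pi)$ times a nonzero factor independent of $\pi$.

At a point with Cartan coordinates $|t_1|\ge|t_2|\ge\dots\ge1$, a section of $I(-s)$ is $O\big(\prod_j|t_j|^{{\rm Re}\,s-(n-1)/2}\big)$. So $\Psi$ lies in the Harish-Chandra Schwartz space for ${\rm Re}\,s<\frac12$, away from the poles of $M(s)$. By the functional equation, its trace vanishes on every irreducible tempered representation of $G$ other than $\pi$. The Plancherel formula [W1] and (d) give
$$\Psi(1)=\pm\,d(\pi)\,c(s)\,\gamma(s+\tfrac12,\phi_\pi,\psi),$$
where $d(\pi)$ is the formal degree. Divide by the same identity for $\St$. All normalizing factors, including the powers of $|2|$, cancel:
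$$\frac{J(s,\pi)}{J(s,\St)}=\pm\,\frac{d(\pi)}{d(\St)}\cdot\frac{\gamma(s+\frac n2,\phi_\pi,\psi)}{\gamma(s+\frac n2,\phi_{\St},\psi)} .$$
The order of $\gamma(s,\phi,\psi)$ at $q^{-s}=0$ lies between $0$ and $a(\phi)+\dim\phi$. So $J(s,\pi)$ has order at most $k_0+a+n$. \hfill$\Box$

\section{Epilogue}

Theorem 4 places no condition on the parameters. Thus the branching problem for non-generic packets, formulated in [GGP2] and studied in [CCW], has the same answer in positive characteristic as over sufficiently close $p$-adic fields. Likewise, R.~Chen's theorem [Ch] that the higher Ext groups vanish for tempered representations of an adjacent pair holds in every characteristic.

We have not settled the following.

\medskip

\noindent{\bf Questions:}

\begin{enumerate}
\item In Theorem 4, the required closeness of the fields depends on the two representations. Can it be bounded in terms of their level alone?
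\item Do the packets of Theorem 2 satisfy endoscopic character identities in characteristic two? Our proof uses no character theory over $F$.
\end{enumerate}

\begin{thebibliography}{GGP2}
\bibitem[De]{De} P.~Deligne, Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$, in the same volume as [Be].
\end{thebibliography}

\end{document}
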